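\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\TT}{\mathbb T}
\newcommand{\Or}{\mathcal O}
\newcommand{\uu}{\mathfrak u}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pp}{\mathfrak p}
\newcommand{\Pe}{\mathcal P^{\uu}}
\newcommand{\Li}{\mathrm{Li}^{\uu}}
\newcommand{\Nm}{\mathrm N}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\LL}{\mathcal L}
\newcommand{\BB}{\mathbf B}
\newcommand{\bpi}{\boldsymbol{\pi}}
\newcommand{\Zmin}{Z^{\min}}

\begin{document}

\title[Rational points and the refined Selmer scheme]{Rational points, the unit equation, and the refined Selmer scheme}
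\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper determines the polynomial identities satisfied by the motivic cocycles of the rational points of $X=\mathbb P^1\backslash\{0,1,\infty\}$. We prove that, over any number field and in any weight, these cocycles are Zariski dense in the union of the refined Selmer schemes. As a consequence we settle Question 1 of Brown's paper \cite{Brown}, and show that his determinants, evaluated on divisors, produce every equation of the refined motivic Chabauty--Kim method. All results are unconditional.

The problem arises as follows. Let $K$ be a number field with ring of integers $\Or$, let $S$ be a finite set of primes, and write $X_S=X(\Or_S)$. Let $U_S$ be the unipotent radical of the Tannaka group of mixed Tate motives over $\Or_S$, and $\Pe_S=\Or(U_S)$ its ring of unipotent periods. Let $\Pi$ be the canonical realisation of the motivic fundamental group of $X$. Its affine ring is spanned by the words $w$ in $e_0=\frac{dz}{z}$ and $e_1=\frac{dz}{1-z}$. The \emph{Selmer scheme} $Z_S$ is the scheme of $\G_m$-equivariant cocycles $U_S\to\Pi$. A point $x\in X_S$ gives a cocycle $c^x$, which we regard as the homomorphism
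$$c^x:\Or(\Pi)\longrightarrow \Pe_S\ ,\qquad w\mapsto \Li_w(x)\ .$$

In weight one, a cocycle $c$ amounts to two elements $a=c(e_0)$ and $b=-c(e_1)$ of $\Or_S^\times\otimes\Q$. For $c=c^x$ they are $x$ and $1-x$, and the ultrametric inequality implies
\begin{equation}\label{cubic}
v(a)\,v(b)\,\big(v(a)-v(b)\big)=0
\end{equation}
at every prime $v$. These equations define the \emph{refined Selmer scheme} $\Zmin_S\subset Z_S$ of Betts and Dogra \cite{BD, BKL}. It is a union of $3^{|S|}$ affine spaces.

The methods of \cite{Kim, Brown, CDL} constrain a point $x$ using only the fact that $c^x$ is a cocycle, sometimes together with (\ref{cubic}). One would like to know whether this is all the algebraic information there is, and whether an abstract cocycle can always be expressed in terms of points.

\subsection{Main result}
The functions on $Z_S$ are filtered by weight (\S\ref{sectcoord}). The coefficients of $c(w)$ in any basis of $\Pe_S$ have weight at most the length $|w|$. If $S\subset T$, then $Z_S$ is a closed subscheme of $Z_T$.

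\begin{thm}\label{main}
Let $K$ be a number field, $S$ a finite set of primes, and $n\geq 1$. There exist a finite set $D\subset X(K)$ and regular functions $n_x$ on $\Zmin_S$, for $x\in D$, with the following property. Let $T\supset S$ be a finite set of primes such that $D\subset X_T$. Then for every $F\in\Or(Z_T)$ of weight $\leq n$ and every point $c$ of $\Zmin_S$,
\begin{equation}\label{interp}
F(c)=\sum_{x\in D} n_x(c)\,F(c^x)\ .
\end{equation}
In particular, $c(w)=\sum_x n_x(c)\,\Li_w(x)$ simultaneously for all words of length $\leq n$.
\end{thm}

Equivalently, a compatible family of functions of bounded weight on the $Z_T$ vanishes at all rational points if and only if it vanishes on every $\Zmin_T$.

\subsection{Virtual $S$-units}
Brown's equations for $X_S$ are determinants whose rows are indexed by known solutions. Since there may be too few of these, he introduced in \cite[\S10]{Brown} the scheme $V^1_D(X_S,M)$ of divisors supported on $D$ whose iterated integrals agree, on a space $M$ of algebra generators, with those of a cocycle unramified outside $S$. He proved that its dimension tends to infinity with $D$, and asked whether it is eventually Zariski dense in the scheme of cocycles.

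\begin{thm}\label{Q1}
Let $\Pi'$ be one of the two quotients of $\Pi$ below, and let $M$ be the span of the Lyndon words in $\Or(\Pi')$. For all sufficiently large $D$, the image of $V^1_D(X_S,M)$ in the scheme of $\Pi'$-valued cocycles is
\begin{enumerate}
\item the entire scheme, if $\Pi'$ is the depth one quotient of any length $n$;
\item exactly the subscheme defined by $(\ref{cubic})$, if $\Pi'$ is the full quotient of length $n\geq 3$.
\end{enumerate}
\end{thm}

Thus the answer is yes for classical polylogarithms. For the full fundamental group and $S\neq\emptyset$ it is no, and (\ref{cubic}) is the only obstruction.

Extend $\Li_w$ linearly to divisors on $X(K)$ with rational coefficients. Having fixed $n$, call a divisor $\xi$ \emph{unramified outside $S$} if $\Li_w(\xi)\in\Pe_S$ for all $|w|\leq n$. This is a linear condition.

\begin{thm}\label{ideal}
Let $p_w\in\Pe_S$ for $|w|\leq n$. The equation $\sum_w p_w\,c(w)=0$ holds on $\Zmin_S$ if and only if $\sum_w p_w\Li_w(\xi)=0$ for every divisor $\xi$ unramified outside $S$. There exist such divisors $\xi_1,\ldots,\xi_N$ for which the equations
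$$\det\begin{pmatrix} c(w_0)&\cdots&c(w_N)\\ \Li_{w_0}(\xi_1)&\cdots&\Li_{w_N}(\xi_1)\\ \vdots&&\vdots\\ \Li_{w_0}(\xi_N)&\cdots&\Li_{w_N}(\xi_N)\end{pmatrix}=0\ ,\qquad |w_i|\leq n\ ,$$
hold on $\Zmin_S$, and span all equations of the above form over the fraction field of $\Pe_S$.
\end{thm}

\subsection{Method}
By Borel's theorem, the coordinates of weight $\geq 2$ on the Selmer scheme can be replaced by single-valued periods. At a rational point these are real-analytic functions of $x$, whereas the coordinates of weight one record the factorisations of $x$ and $1-x$. We must show that the two kinds of function are independent.

Let $E=K\otimes\R$, and let $\Omega\subset E$ be a small open ball centred at $\frac12$. We call real-analytic functions $\Phi_1,\ldots,\Phi_N:\Omega\to\C$ \emph{independent over logarithms} if a relation $\sum_l Q_l(\log x,\log(1-x))\,\Phi_l(x)=0$, with complex polynomials $Q_l$ on the real vector space $E^2$, forces every $Q_l$ to be zero. A function on a $\Q$-vector space is a polynomial of degree $\leq n$ if it is so on each finite-dimensional subspace.

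\begin{thm}\label{rigid}
Let $\Phi_1,\ldots,\Phi_N$ be independent over logarithms. Let $F_l:(K^\times\otimes\Q)^2\to\C$ be polynomials of degree $\leq n$ such that
$$\sum_l F_l(x,1-x)\,\Phi_l(x)=0\qquad\hbox{for all } x\in K\cap\Omega\ .$$
Then $F_l(a,b)=0$ for all $l$, whenever $(a,b)$ satisfies $(\ref{cubic})$ at every prime.
\end{thm}

No growth condition is imposed on the $F_l$. We test the relation on solutions of the unit equation whose three terms are products of many primes. Each monomial of $F_l$ involves at most $n$ of these primes. The circle method shows that any bounded number of them are distributed as in a continuous model (\S\ref{sectcount}), and in that model the relation is impossible (\S\ref{sectreal}).

\subsection{Earlier work}
The proposal to exploit the abundance of $T$-units \cite{EST} for large $T$ is Brown's \cite[\S10]{Brown}. The coordinates on $Z_S$ which we use are standard; see \cite{Lu, CDL}. Theorem \ref{rigid} is a relative of the theorem of Erd\H os \cite{Erdos} that a monotone additive function is a multiple of the logarithm. The circle method was applied to smooth solutions of $a+b=c$ by Lagarias and Soundararajan \cite{LS} and by Harper \cite{Harper}. We need a version with large coefficients over a number field, and prove it below.

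Kupers, Rudenko and Sierra \cite{KRS} recently showed that multiple polylogarithms in arbitrarily many variables span all framed mixed Tate motives over $K$. Theorem \ref{main} allows only one variable, and prescribes all iterated integrals of one divisor at the same time. A special case is the surjectivity statement in Zagier's conjecture \cite{Zagier, BeDe}, which to our knowledge appears in the literature for general $K$ only in weights $\leq 4$ \cite{Gon, GR}; see \S\ref{sectZagier}.

We do not prove Kim's conjecture that the $p$-adic equations cut out $X_S$ exactly. Nor do we treat curves of higher genus, for which finiteness of the Chabauty--Kim locus over $\Q$ is the subject of \cite{Zehavi}.

\section{Background on periods and cocycles}

\subsection{Mixed Tate motives}
We refer to \cite{DeGo} and \cite[\S\S3, 7]{Brown}, and divide all weights by two. For a finite set of primes $T$, the Tannaka group for the canonical fiber functor $\omega$ is $U_T\rtimes\G_m$. The graded Lie algebra $\uu_T$ of $U_T$ is free, and $\Pe_T$ is the graded dual of its enveloping algebra. The primitive elements of $\Pe_T$ are $\Or_T^\times\otimes\Q$ in weight one, and $K_{2m-1}(K)\otimes\Q$ in weight $m\geq 2$.

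Choose a basis $f_{m,i}$ of each of the latter spaces, and dual elements $\tau_{m,i}$ of weight $m$ in $\varprojlim_T\uu_T$. For each $T$, their images and a basis of the weight one part generate $\uu_T$ freely.

The group $\Pi$ is based at the tangent vector $1$ at $0$. It is a mixed Tate object over $\Z$, so the weight one part of $\uu_T$ acts trivially on it. The shuffle algebra $\Or(\Pi)$ is the polynomial ring on the Lyndon words, which we take for the ordering $e_1<e_0$. The cocycle $c^x$ is defined by $g({}_x1_0)={}_x1_0\,c^x_g$, where ${}_x1_0$ is the canonical path. It is trivial on $\G_m$.

\subsection{Coordinates}\label{sectcoord}
For a Lyndon word $w$ of length $m\geq2$, set $t_{w,i}(c)=\langle c(w),\tau_{m,i}\rangle$ and give this function weight $m$. Give the linear coordinates of $a$ and $b$ weight one.

\begin{lem}\label{coord}
The ring $\Or(Z_T)$ is the polynomial ring in the coordinates of $a,b$ and the $t_{w,i}$. For any word $w$, the coefficients of $c(w)$ have weight $\leq|w|$. If $w$ is a Lyndon word of length $m\geq 2$, then
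$$c(w)=\sum_i t_{w,i}(c)\,f_{m,i}+\big(\hbox{terms involving only coordinates of weight}<m\big)\ .$$
\end{lem}
\begin{proof}
An equivariant cocycle is the same as a graded section of $\Pi\rtimes U_T\to U_T$. Write the induced map of Lie algebras as $\tau\mapsto(\dot c(\tau),\tau)$. By freeness, the elements $\dot c(\tau)$ for $\tau$ a generator are arbitrary elements of $\mathrm{Lie}\,\Pi$ of the same weight as $\tau$. Their pairings with Lyndon words are coordinates, which proves the first claim.

The pairing of $c(w)$ with a product $\tau_1\cdots\tau_j$ of generators of total weight $|w|$ is a fixed linear form in $(\dot c(\tau_1),\tau_1)\cdots(\dot c(\tau_j),\tau_j)$. It therefore has weight $\leq|w|$, and if $j\geq2$ it involves only coordinates of weight $<|w|$. Since the $f_{m,i}$ vanish on products with $j\geq 2$, the last claim follows.
\end{proof}

These coordinates are compatible with the inclusions $Z_S\subset Z_T$. The equations (\ref{cubic}) for different $v$ involve disjoint sets of variables. Hence $\Zmin_S$ is reduced, and its rational points are dense.

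\subsection{Single-valued periods}
We recall the construction of \cite{BrSV}. An embedding $\sigma:K\to\C$ gives a comparison isomorphism $\mathrm{comp}_\sigma:\omega\otimes\C\to\omega_\sigma\otimes\C$ with the Betti functor. Both functors take values in $\Q$-vector spaces, so we can conjugate the coefficients and form
$$s_\sigma=\overline{\mathrm{comp}}_\sigma^{\,-1}\,\mathrm{comp}_\sigma\ .$$
This acts on $\Q(1)$ by $-1$, so $s_\sigma=s'_\sigma\cdot(-1)$ with $s'_\sigma\in U_T(\C)$. Evaluation at $s'_\sigma$ is a homomorphism $\mathrm{sv}_\sigma:\Pe_T\to\C$, compatible with enlarging $T$.

On an extension of $\Q(0)$ by $\Q(m)$ with period $\lambda$, its value is $\pm(\bar\lambda-(-1)^m\lambda)$. It is therefore a non-zero multiple of the real regulator. Let $\Sigma_m$ consist of one embedding for each complex place, together with the real embeddings if $m$ is odd. Borel's theorem \cite{Borel}, with the comparison of regulators (see \cite[\S\S1, 2]{DeGo}), says that for $m\geq2$
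\begin{equation}\label{borel}
\hbox{the matrix }\ \big(\mathrm{sv}_\sigma(f_{m,i})\big)_{\sigma\in\Sigma_m,\,i}\ \hbox{ is square and invertible.}
\end{equation}
For a Lyndon word $w$ of length $m\geq 2$ and $\sigma\in\Sigma_m$, define a function of weight $\leq m$ by $\LL_{\sigma,w}(c)=\mathrm{sv}_\sigma(c(w))$.

\begin{prop}\label{sv}
(i) The ring $\Or(Z_T)\otimes\C$ is the polynomial ring in the coordinates of $a,b$ and the $\LL_{\sigma,w}$. Giving $\LL_{\sigma,w}$ weight $|w|$ defines the same filtration as before.

(ii) The functions $x\mapsto\LL_{\sigma,w}(c^x)$ on $K\cap\Omega$ extend to real-analytic functions on $\Omega$. Any finite set of distinct monomials in them is independent over logarithms.
\end{prop}
\begin{proof}
Part (i) follows from lemma \ref{coord} and (\ref{borel}), by induction on the weight.

For $z$ near $\frac12$, let $L(z)\in\Pi(\C)$ be the series of iterated integrals along the path which follows the real axis to $\frac12$ and then goes straight to $z$. Its coefficients $L_w(z)$ are holomorphic, and $\overline{L(z)}=L(\bar z)$. This path is a rational point of the Betti torsor. So for $z=\sigma x$, the element $s_\sigma$ sends ${}_x1_0\,L(z)$ to ${}_x1_0\,L(\bar z)$. It follows that
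$$c^x_{s'_\sigma}=c^x_{s_\sigma}=L(\bar z)\,s_\sigma(L(z))^{-1}\ .$$
The action of $s'_\sigma$ changes a word only by shorter words. Hence, for $w$ Lyndon of length $m$,
\begin{equation}\label{leading}
\LL_{\sigma,w}(c^x)=L_w(\bar\sigma x)-(-1)^mL_w(\sigma x)+\cdots\ ,
\end{equation}
where the omitted terms form a polynomial in the $L_{w'}(\sigma x)$ and $L_{w'}(\bar\sigma x)$ with $|w'|<m$.

The functions $L_w(z)$ are linearly independent \cite{Chen}, so those indexed by Lyndon words are algebraically independent. The embeddings of $K$ are independent complex coordinates on $E\otimes\C$. Therefore the $L_w(\sigma x)$, for all Lyndon words $w$ and all embeddings $\sigma$, are algebraically independent on $\Omega$. Those with $|w|=1$ are linear coordinates of $(\log x,\log(1-x))$. The leading terms in (\ref{leading}) are non-zero by the definition of $\Sigma_m$, and involve disjoint sets of variables. Part (ii) follows.
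\end{proof}

\section{Background on prime elements}\label{sectprimes}

\subsection{Six sets of primes}
Let $d=[K:\Q]$, and identify $E=\R^{r_1}\times\C^{r_2}$ with $\R^d$. Write $\Nm$ for the absolute norm, $\varphi(\mm)=|(\Or/\mm)^\times|$, and $e(t)=e^{2\pi it}$. Fix $\epsilon>0$ so small that $\exp:E\to E^\times$ sends no non-zero point of $[-20\epsilon,20\epsilon]^d$ to a unit of $\Or$. Put $B=[-\epsilon,\epsilon]^d$.

Let $P$ be large and $\Lambda=\log P$. Implied constants may depend on all data fixed before $P$. For $j\in\{1,2,3\}$ and each sign, let $\QQ_j^\pm$ be the set of prime elements of $\Or$ of the form
$$\pi=P\exp(y\pm3j\epsilon)\ ,\qquad y=y(\pi)\in B\ .$$
These six sets are disjoint, and distinct elements of their union generate distinct ideals. Give $\pi$ the mass $\nu(\pi)=\kappa_0\log\Nm\pi/\Nm\pi$.

We use Mitsui's form of the Siegel--Walfisz theorem \cite{Mitsui}. After partial summation it reads as follows, for a suitable constant $\kappa_0>0$. For every fixed $A$, every ideal $\mm$ with $\Nm\mm\leq\Lambda^A$, every invertible class $t$, and every box $B'\subset B$,
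\begin{equation}\label{mitsui}
\nu\big\{\pi\in\QQ_j^\pm:\ \pi\equiv t \bmod\mm,\ \ y(\pi)\in B'\big\}=\frac{\mathrm{vol}(B')}{\varphi(\mm)}+O(\Lambda^{-A})\ .
\end{equation}
By unique factorisation of ideals, an $m$-fold multiplicative convolution $g$ of these six measures satisfies
\begin{equation}\label{conv}
\|g\|_1\ll1\ ,\qquad\|g\|_\infty\ll\Lambda^mP^{-md}\ ,\qquad\mathrm{supp}\,g\subset\{|u|\ll P^m\}\ .
\end{equation}

\subsection{Removing exceptional primes}
For a character $\chi$ of $(\Or/\mm)^\times$, extended by zero, and $\eta\in\R^d$, set
$$\hat\nu_j^\pm(\chi,\eta)=\sum_{\pi\in\QQ_j^\pm}\nu(\pi)\,\chi(\pi)\,e(\eta\cdot y(\pi))\ .$$
We shall need moduli larger than $P$. We obtain them by a large sieve argument in the manner of Linnik.

\begin{lem}\label{prune}
Fix $r\geq1$. One can delete $P^{o(1)}$ elements from the sets $\QQ_j^\pm$ so that the following holds for every fixed $A$. Let $\mm=\mm_0\mm_1$, where $\Nm\mm_0\leq\Lambda^A$ and $\mm_1$ is a product of at most $4r$ of the remaining primes. Then for $\chi$ modulo $\mm$ and $|\eta|\leq\Lambda^A$,
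$$\hat\nu_j^\pm(\chi,\eta)=\mathbf 1_{\chi\ \mathrm{principal}}\int_Be(\eta\cdot y)\,dy+O(\Lambda^{-A})\ .$$
\end{lem}
\begin{proof}
Let $C=4rd+1$ and $\delta=\exp(-\sqrt\Lambda)$. There are $O(P^{2C})$ primitive characters with conductor of norm $\leq P^C$. Call one of them bad if $|\hat\nu_j^\pm(\chi,\eta)|\geq\delta$ for one of the six sets and some $|\eta|\leq1/\delta$.

For two distinct such characters, $\chi\bar\chi'$ has mean zero and is periodic modulo a positive integer $\leq P^{2C}$. Its sum over a box of side $Y\asymp P^{4C}$, taken with respect to a $\Z$-basis of $\Or$, is thus $O(P^{2C}Y^{d-1})$. So the Gram matrix of the characters on this box has norm $O(Y^d)$. Applying this to a $4C$-fold convolution and using (\ref{conv}), we find
$$\sum_\chi|\hat\nu_j^\pm(\chi,\eta)|^{8C}\ll\Lambda^{4C}\qquad\hbox{for every }\eta\ .$$
The sums $\hat\nu_j^\pm$ are uniformly Lipschitz in $\eta$, so it is enough to consider $\delta^{-O(1)}$ values of $\eta$. Hence there are $\delta^{-O(1)}$ bad characters. Each conductor is divisible by $O(1)$ of our primes. Delete all the primes dividing a bad conductor. Their total mass is $P^{-d+o(1)}$, so (\ref{mitsui}) remains valid.

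Now let $\chi$ be as in the statement. Replacing it by the associated primitive character changes the sum by $P^{-d+o(1)}$. If the conductor divides $\mm_0$, apply (\ref{mitsui}) on small boxes, with a larger value of $A$. Otherwise the conductor is divisible by a remaining prime, so the character is not bad.
\end{proof}

From now on $\QQ_j^\pm$ denotes the pruned set.

\section{Some real analysis}\label{sectreal}

\subsection{Functions of bounded order}
Let $\BB$ be a cube centred at the origin of a Euclidean space $V$. Let $h_k$ be the $k$-fold convolution of its indicator function.

A function in $L^2(\BB^k)$ has \emph{order} $\leq n$ if it is a sum of square-integrable functions, each depending on at most $n$ of the variables $y_1,\ldots,y_k\in\BB$. Only zero has order $\leq-1$. Such a function has an orthogonal (Hoeffding) decomposition $F=\sum_{|I|\leq n}F_I$. Here $F_I$ is the alternating sum, over $J\subset I$, of the averages of $F$ over the variables outside $J$.

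Let $\rho$ be a finite positive measure on $V$ with compact support. For $o\in V$, define a measure $\rho_{k,o}$ on $\BB^k$ by
$$\int G\,d\rho_{k,o}=\iint G\Big(y_1,\ldots,y_{k-1},\,z-o-\sum_{i<k}y_i\Big)\,dy_1\cdots dy_{k-1}\,d\rho(z)\ ,$$
where $G$ is extended by zero. It is symmetric in the $k$ variables. For $|I|<k$, its projection to $\BB^I$ has the bounded density $\int h_{k-|I|}(z-o-\sum_Iy_i)\,d\rho(z)$. So if $k>n$, a function of order $\leq n$ defines, through its decomposition, an element of $L^2(\rho_{k,o})$ of norm $O(\|F\|)$, uniformly in $o$.

\subsection{A lower bound}
Let $\Psi_1,\ldots,\Psi_N$ be continuous functions on the support of $\rho$. Assume that
\begin{equation}\label{indep}
\hbox{if $Q_l$ are polynomials on $V$ and $\sum_l Q_l\Psi_l=0$ in $L^2(\rho)$, then all $Q_l=0$.}
\end{equation}

\begin{prop}\label{coercive}
Let $n\geq-1$ and let $\mathcal K\subset V$ be compact. For every sufficiently large $k$ there exists $\delta>0$ such that
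$$\int\Big|\sum_lF_l(y)\,\Psi_l\big(o+\textstyle\sum_iy_i\big)\Big|^2d\rho_{k,o}\ \geq\ \delta\sum_l\|F_l\|^2$$
for all $o\in\mathcal K$ and all $F_l\in L^2(\BB^k)$ of order $\leq n$.
\end{prop}
\begin{proof}
We use induction on $n$, the case $n=-1$ being trivial. Take $k>n+2$ so large that the result holds for $n-1$, $k-2$ and $\mathcal K+2\BB$, and so that $h_k>0$ on $\mathrm{supp}\,\rho-\mathcal K$. If the result fails, there is a sequence $(o^{(m)},F^{(m)})$ with $o^{(m)}\to o$ and $\sum_l\|F_l^{(m)}\|^2=1$, along which the integral tends to zero.

\emph{Approximate invariance.} For $i\neq i'$ and $t\in V$, let
$$\Delta_tF(y)=F(\ldots,y_i+t,\ldots,y_{i'}-t,\ldots)-F(y)\ ,$$
wherever both terms are defined. For fixed $y_i,y_{i'}$, this has order $\leq n-1$ in the other $k-2$ variables, because the terms not involving $y_i$ or $y_{i'}$ cancel. Apply the induction hypothesis at the point $o^{(m)}+y_i+y_{i'}$, and integrate over $y_i,y_{i'}$. The shift preserves $\sum y_i$, so the left-hand side which results is at most four times the original integral. Hence
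\begin{equation}\label{almost}
\sup_t\|\Delta_tF_l^{(m)}\|\longrightarrow0\ .
\end{equation}

\emph{Compactness.} Let $G^{(m)}$ be the average of $F_l^{(m)}$ over the variables outside a set $J$ with $|J|\leq n$. Take $i\in J$ and $i'\notin J$. When $y_i$ is moved by $t$ within $\BB$, the function $G^{(m)}$ changes by an integral of $\Delta_tF_l^{(m)}$, plus integrals of $F_l^{(m)}$ in which $y_{i'}$ ranges over a set of measure $O(|t|)$. By (\ref{almost}) and Cauchy--Schwarz, this change has norm $O(|t|^{1/2})+o(1)$.

It follows that $G^{(m)}$ is within $O(s^{1/2})+o(1)$ of its average over a subdivision of $\BB^J$ into cubes of side $s$. For each $s$, these averages form a bounded set in a finite-dimensional space. So the sequence $G^{(m)}$ is precompact. Passing to a subsequence, $F_l^{(m)}\to F_l$ in $L^2$, where the $F_l$ have order $\leq n$, are not all zero, and satisfy $\Delta_tF_l=0$.

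\emph{The limit.} In the sense of distributions on the open cube, a derivative of $F_l$ with respect to $y_i$ equals the same derivative with respect to $y_{i'}$. Any derivative of order $n+1$ can thus be distributed over $n+1$ different variables, and so vanishes. Therefore $F_l=Q_l(\sum y_i)$ for a polynomial $Q_l$.

The norm of $F_l^{(m)}-F_l$ in $L^2(\rho_{k,o^{(m)}})$ tends to zero, so in the limit
$$\int\Big|\sum_lQ_l(z-o)\Psi_l(z)\Big|^2h_k(z-o)\,d\rho(z)=0\ .$$
This contradicts (\ref{indep}).
\end{proof}

\section{Counting solutions to the unit equation}\label{sectcount}

\subsection{Statement}
Call $a_1,a_2,a_3\in\Or\backslash\{0\}$ \emph{admissible} if they are positive at the real places, generate pairwise coprime ideals, and every prime above $2$ divides $a_1a_2a_3$. Fix such a triple and logarithms $\log a_j\in E$. Fix $r\geq1$, and prune as in lemma \ref{prune}.

A \emph{block} is a sextuple $\bpi=(\pi_j^\pm)$ in $\QQ=\prod_{j,\pm}\QQ_j^\pm$. It has mass $\nu(\bpi)=\prod\nu(\pi_j^\pm)$ and position $y(\bpi)\in\BB$, where $\BB=B^6\subset V=E^6$. Given $k$ blocks, consider the equation
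\begin{equation}\label{unit}
a_1u_1+a_2u_2=a_3u_3\ ,\qquad\hbox{where}\quad u_j=\prod_{i=1}^k\pi_{i,j}^+\pi_{i,j}^-\ .
\end{equation}
For $z=(z_j^\pm)\in V$, put $\lambda_j(z)=\log a_j+z_j^++z_j^-$. Set $H=P^{2k}$. At $z=\sum_iy(\bpi_i)$ we have $a_ju_j=He^{\lambda_j(z)}$. So (\ref{unit}) says that $z$ lies on the submanifold
$$\mathcal Y=\{e^{\lambda_1}+e^{\lambda_2}-e^{\lambda_3}=0\}\subset V\ .$$
Its defining map $V\to E$ is a submersion. Let $\rho_0$ be the smooth positive measure on $\mathcal Y$ which is the quotient of the Lebesgue measures on $V$ and $E$.

\begin{prop}\label{count}
There is a constant $\kappa>0$ with the following property. Fix $k\geq5r+d+3$ and a continuous function $\phi$ on $V$ with compact support. As $P\to\infty$, uniformly in $\bpi_1,\ldots,\bpi_r\in\QQ$,
$$H^d\sum\nu(\bpi_{r+1})\cdots\nu(\bpi_k)\,\phi\Big(\sum_{i=1}^ky(\bpi_i)\Big)=\kappa\int\phi(z)\,h_{k-r}(z-o)\,d\rho_0(z)+o(1)\ .$$
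The sum is over all $\bpi_{r+1},\ldots,\bpi_k\in\QQ$ satisfying $(\ref{unit})$, and $o=\sum_{i\leq r}y(\bpi_i)$.
\end{prop}

The rest of this section is the proof. Both sides are positive functionals of $\phi$. By uniform approximation we may therefore assume that $\phi=\prod_j\phi_j(z_j^+,z_j^-)$, with each $\phi_j$ smooth and compactly supported.

\subsection{Fourier expansion}
Let $A_1,A_2,A_3$ be the products of $a_1,a_2,-a_3$ with the corresponding $2r$ fixed primes. They are pairwise coprime, and all their conjugates have size $\asymp P^{2r}$. Put $\Delta=A_1A_2A_3$ and $D_j=\Delta/A_j$.

For $u\in\Or$, let $g_j(u)$ be the total mass, weighted by $\phi_j$, of the choices of the other $2(k-r)$ primes of $u_j$ whose product is $u$. It is supported on elements prime to $D_j$.

Let $\TT=\mathrm{Hom}(\Or,\R/\Z)$, with its $\Or$-module structure and Haar probability measure. Write $\TT[\mm]$ for the subgroup killed by $\mm$. An element $\beta\in E$ defines the point $u\mapsto\mathrm{Tr}(\beta u)$ of $\TT$. With $\hat g(\alpha)=\sum_ug(u)e(\alpha(u))$, the sum to be evaluated is
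\begin{equation}\label{circle}
\int_\TT\prod_j\hat g_j(A_j\theta)\,d\theta=\frac1{\Nm\Delta}\int_\TT\ \sum_{\Delta\theta=\psi}\ \prod_j\hat g_j(A_j\theta)\,d\psi\ .
\end{equation}
For a function $G$ on $\TT$, write $\|G\|_{j,\psi}^2=\sum_{D_j\alpha=\psi}|G(\alpha)|^2$. The inner sum in (\ref{circle}) runs over a coset of $\TT[\Delta]=\bigoplus_j\TT[A_j]$. The element $A_j\theta$ is independent of the $j$th component, and runs once through the solutions of $D_j\alpha=\psi$ as the other two vary. The Loomis--Whitney inequality, which is two applications of Cauchy--Schwarz, gives
\begin{equation}\label{LW}
\sum_{\Delta\theta=\psi}\ \prod_j|G_j(A_j\theta)|\leq\prod_j\|G_j\|_{j,\psi}
\end{equation}
for any functions $G_j$. Furthermore, Parseval's identity and (\ref{conv}) give
\begin{equation}\label{mean}
\int_\TT\|\hat g_j\|_{j,\psi}^2\,d\psi=\Nm D_j\,\|g_j\|_2^2\ll\Lambda^{2k}\,\Nm\Delta\,H^{-d}\ .
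\end{equation}

\subsection{Minor arcs}
We use Vinogradov's lemma in the form of \cite[Lemma 3.2]{GT}. Suppose that $0<\delta<\frac12$, and that $m\alpha\in\R/\Z$ lies in an interval of length $\delta'\leq\delta/2$ for at least $\delta Y$ integers $1\leq m\leq Y$. Then $\|q\alpha\|\ll\delta'\delta^{-O(1)}/Y$ for some integer $0<q\ll\delta^{-O(1)}$.

\begin{lem}\label{minor}
There is a fixed positive power $R$ of $\Lambda$ such that $\|\hat g_1\|_{1,\psi}\leq\Lambda^{-2k-1}$, unless
\begin{equation}\label{major}
\psi=\psi_0+\Delta\beta\ ,\qquad\hbox{where $\psi_0$ has order $\leq R$ and $|\beta|\leq R/H$.}
\end{equation}
\end{lem}
\begin{proof}
Choose $\alpha_0$ with $D_1\alpha_0=\psi$. By duality there is a function $\gamma$ on $\Or/D_1$, of mean square one, such that
$$\|\hat g_1\|_{1,\psi}=\Big|\sum_ug_1(u)\,\gamma(u)\,e(\alpha_0(u))\Big|\ .$$
Fourier inversion of $\phi_1$ separates the primes in $\QQ_1^+$ from those in $\QQ_1^-$. So it suffices to bound
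$$W=\sum_{u,v}g'(u)\,g''(v)\,\gamma(uv)\,e(\alpha_0(uv))\ ,$$
where, with $Y=P^{k-r}$, the functions $g',g''$ are $O(\Lambda^kY^{-d})$ and are supported on elements of size $O(Y)$ prime to $D_1$.

Fix a $\Z$-basis $\omega_1=1,\omega_2,\ldots,\omega_d$ of $\Or$. Apply Cauchy--Schwarz in $u$, and enlarge its range to the elements $u_0+D_1t$. Here $u_0$ runs over representatives of $\Or/D_1$ of size $O(P^{4r})$, and $t$ over a coordinate box of side $L\asymp YP^{-4r}\geq P$. For $v,v'$ prime to $D_1$ we have $\sum_{u_0}|\gamma(u_0v)\gamma(u_0v')|\leq\Nm D_1$. Since $\Nm D_1L^d\asymp Y^d$, expanding the square gives
$$|W|^2\ll\frac{\Lambda^{O(1)}}{Y^d}\sum_{|v|\ll Y}\Big|\frac1{L^d}\sum_te(\psi(tv))\Big|\ll\frac{\Lambda^{O(1)}}{Y^d}\sum_{|v|\ll Y}\min\Big(1,\frac1{L\|\psi(v)\|}\Big)\ .$$
The second bound comes from summing over the first coordinate of $t$.

If $|W|\gg\Lambda^{-2k-1}$, then $\|\psi(v)\|\leq\Lambda^{O(1)}/L$ for a proportion $\Lambda^{-O(1)}$ of the $v$. For each $i$, the same is true on some line parallel to $\omega_i$. Vinogradov's lemma gives $q_i\leq\Lambda^{O(1)}$ with $\|q_i\psi(\omega_i)\|\leq\Lambda^{O(1)}/LY$. Now $LY\asymp HP^{-6r}$, and the conjugates of $\Delta$ have size $\asymp P^{6r}$. This proves (\ref{major}).
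\end{proof}

By (\ref{LW}) and (\ref{mean}), the $\psi$ which are not of the form (\ref{major}) contribute $O(\Lambda^{-1}H^{-d})$ to (\ref{circle}).

\subsection{Major arcs}
For large $P$ the representation (\ref{major}) is unique. The remaining $\theta$ are thus uniquely of the form $\theta_0+\beta$, with $\psi_0=\Delta\theta_0$ of order $q\leq R$ and $|\beta|\leq R/H$.

For a torsion point $\alpha\in\TT$ with annihilator $\mathfrak q$, let $\mathfrak s(\alpha)=\mu(\mathfrak q)/\varphi(\mathfrak q)$. This is the average of $e(\alpha(u))$ over the invertible classes modulo any multiple of $\mathfrak q$. Write $h_{k-r}(z)=\prod_jh(z_j)$ with $z_j=(z_j^+,z_j^-)\in E^2$, and put
$$J_j(\beta)=\int_{E^2}\phi_j(z_j)\,e\big(\pm\mathrm{Tr}(\beta e^{\lambda_j})\big)\,h(z_j-o_j)\,dz_j\ ,$$
with the minus sign only for $j=3$.

\begin{lem}\label{majorlem}
Let $\mm=qD_j\Or$ with $q\leq R$, and let $|\beta|\leq R/H$. For every fixed $A$,
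$$\sum_{\alpha\in\TT[\mm]}\big|\hat g_j(\alpha+A_j\beta)-\mathfrak s(\alpha)J_j(H\beta)\big|^2\ll\Lambda^{-A}\ .$$
\end{lem}
\begin{proof}
The support of $g_j$ is prime to $\mm$. Let $G(\chi)=\sum_ug_j(u)e(\mathrm{Tr}(A_j\beta u))\chi(u)$. By Parseval's identity on $\Or/\mm$ and on its unit group, the sum equals
$$\frac{\Nm\mm}{\varphi(\mm)}\Big(|G(\chi_0)-J_j(H\beta)|^2+\sum_{\chi\neq\chi_0}|G(\chi)|^2\Big)\ ,$$
where $\chi_0$ is principal. The first factor is $O(R^d)$.

Let $\Theta$ be the function $\phi_j\cdot e(\pm\mathrm{Tr}(H\beta e^{\lambda_j}))$ on $E^2$, translated by $o_j$. Its Fourier transform is $O((1+|\eta|/R)^{-A'})$ for every $A'$, and
$$G(\chi)=\int\hat\Theta(\eta)\ \hat\nu_j^+(\chi,\eta^+)^{k-r}\ \hat\nu_j^-(\chi,\eta^-)^{k-r}\,d\eta\ .$$
We have $P^{k-r}\geq qP^{4r}$. So by (\ref{conv}), a $(k-r)$-fold convolution gives mass $O(\Lambda^k/\Nm\mm)$ to each class modulo $\mm$. By orthogonality,
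$$\sum_\chi|\hat\nu_j^+(\chi,\eta^+)|^{2(k-r)}\ll\Lambda^k\qquad\hbox{for every }\eta^+\ .$$
By Minkowski's inequality, the range $|\eta|>R^2$ therefore contributes less than any negative power of $\Lambda$ to the $\ell^2$ norm in $\chi$. For $|\eta|\leq R^2$ and $\chi\neq\chi_0$, lemma \ref{prune} shows that $\hat\nu_j^-$ is smaller than any such power. For $\chi=\chi_0$, the same lemma allows us to replace both sums $\hat\nu_j^\pm$ by integrals over $B$, which yields $J_j(H\beta)$.
\end{proof}

There are $O(R^{d+1})$ possible $\psi_0$, and the solutions of $D_j\alpha=\psi_0$ lie in $\TT[\mm]$. Also $\sum_{\TT[\mm]}|\mathfrak s|^2=\Nm\mm/\varphi(\mm)$. By (\ref{LW}) and lemma \ref{majorlem}, we may replace the three factors in turn by their approximations, with total error $o(H^{-d})$. Up to a positive constant depending only on $K$, the result is
$$H^{-d}\ \Big(\sum_{\theta_0}\prod_j\mathfrak s(A_j\theta_0)\Big)\ \int_{|\beta|\leq R}J_1J_2J_3(\beta)\,d\beta\ .$$

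Each prime divides at most one $A_j$, so only those $\theta_0$ with squarefree annihilator contribute. The sum over all torsion points converges absolutely, and equals
$$\prod_{\pp\mid\Delta}\Big(1+\frac1{\Nm\pp-1}\Big)\prod_{\pp\nmid\Delta}\Big(1-\frac1{(\Nm\pp-1)^2}\Big)\ .$$
The terms omitted from our sum total $O(\sum_{\Nm\mathfrak q>R}\varphi(\mathfrak q)^{-2})=o(1)$. The $6r$ large primes in $\Delta$ change the product by a factor $1+o(1)$. So the sum tends to the same product with $a_1a_2a_3$ in place of $\Delta$. This is positive, because every prime of norm $2$ divides $a_1a_2a_3$.

Finally, $J_j$ is the Fourier transform of the image of $\phi_j(z_j)h(z_j-o_j)\,dz_j$ under the submersion $\pm e^{\lambda_j}$. As $k-r\geq d+3$, this image has a compactly supported density of class $C^{d+1}$, with bounds uniform in $o$. So $\int_EJ_1J_2J_3$ converges absolutely and uniformly. By Fourier inversion, it is a fixed positive multiple of $\int\phi(z)h_{k-r}(z-o)\,d\rho_0(z)$. This proves proposition \ref{count}.

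\section{Main argument}

\subsection{Proof of theorem \ref{rigid}}
We may assume $n\geq1$. It is enough to prove that
\begin{equation}\label{goal}
F_l(a_1/a_3,\,a_2/a_3)=0\qquad\hbox{for every admissible triple.}
\end{equation}
Indeed, let $(a,b)$ satisfy (\ref{cubic}). Choose a finite set $T$ containing the primes above $2$ and the supports of $a$ and $b$. Partition it so that $v(b)=0$ on $T_1$, $v(a)=0$ on $T_2$, and $v(a)=v(b)$ on $T_3$. Then $(a,b)=(a_1/a_3,a_2/a_3)$ for some $a_j\in\Or_{T_j}^\times\otimes\Q$. In the product of these three spaces, the admissible triples include all points of a lattice which lie in a certain non-empty open cone. They are therefore Zariski dense.

\subsubsection{The continuous model}
Fix an admissible triple and put $r=2n$. Choose $z_0\in\mathcal Y$ with $\lambda_1=\lambda_2=\log\frac12$ and $\lambda_3=0$. Let $\phi\geq0$ be continuous, positive at $z_0$, and supported close to it. Set
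$$\rho=\phi\rho_0\ ,\qquad x(z)=e^{\lambda_1-\lambda_3}\ ,\qquad\Psi_l(z)=\Phi_l(x(z))\ .$$
On $\mathcal Y$ near $z_0$ we have $\lambda_1-\lambda_3=\log x$ and $\lambda_2-\lambda_3=\log(1-x)$, and the $4d$ complementary affine coordinates are unconstrained. The $\Phi_l$ are analytic and independent over logarithms, so (\ref{indep}) holds. Fix $k$ large enough for proposition \ref{count}, and for proposition \ref{coercive} with $\mathcal K=\{0\}$.

\subsubsection{Comparison}
On the whole of $\QQ^k$, define
$$G_l(\bpi_1,\ldots,\bpi_k)=F_l\Big(\frac{a_1u_1}{a_3u_3},\frac{a_2u_2}{a_3u_3}\Big)\ .$$
Since $F_l$ has degree $\leq n$, this is a sum of functions of at most $n$ blocks. We claim that $G_l$ is identically zero for large $P$.

Divide $B$ into cubes of side $\asymp1/\Lambda$. By (\ref{mitsui}), the primes of $\QQ_j^\pm$ lying over each cube have mass asymptotic to its volume. Cut each cube into pieces indexed by these primes, with volumes proportional to their masses. Taking products gives a measurable surjection $\varpi:\BB\to\QQ$ such that, uniformly,
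\begin{equation}\label{transport}
\mathrm{vol}\,\varpi^{-1}(\bpi)=(1+o(1))\,\nu(\bpi)\ ,\qquad y(\varpi(y'))=y'+o(1)\ .
\end{equation}
The pull-back $\tilde G_l$ of $G_l$ to $\BB^k$ has order $\leq n$. Its orthogonal components also factor through $\varpi$. They give a decomposition $G_l=\sum_{|I|\leq n}G_{l,I}$ on $\QQ^k$, in which each term has $\nu$-norm $O(\|\tilde G_l\|)$.

At a solution of (\ref{unit}) with $z=\sum y(\bpi_i)$ in the support of $\phi$, the point $x(z)=a_1u_1/a_3u_3$ lies in $K\cap\Omega$, and $G_l=F_l(x,1-x)$. By hypothesis, then,
$$0=H^d\sum_{\mathrm{solutions}}\nu(\bpi_1)\cdots\nu(\bpi_k)\,\phi(z)\,\Big|\sum_{l,I}G_{l,I}\Psi_l(z)\Big|^2\ .$$
Expand the square. The number of terms is independent of $P$, and each product $G_{l,I}\overline{G_{l',I'}}$ depends on at most $r$ blocks. Sum over the other $k-r$ blocks using proposition \ref{count}, with the test function $\phi\Psi_l\overline{\Psi_{l'}}$. Then use (\ref{transport}) to turn the remaining sum into an integral. Both steps have errors which are uniform in the $r$ blocks, so Cauchy--Schwarz gives
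$$0=\kappa\int\Big|\sum_l\tilde G_l(y)\,\Psi_l\big(\textstyle\sum_iy_i\big)\Big|^2d\rho_{k,0}+o\Big(\sum_l\|\tilde G_l\|^2\Big)\ .$$
By proposition \ref{coercive}, the right-hand side is at least $(\kappa\delta-o(1))\sum_l\|\tilde G_l\|^2$. So $\tilde G_l=0$ for large $P$. Every fiber of $\varpi$ has positive measure, and the claim follows.

\subsubsection{Removing the large primes}
The sets $\QQ_j^\pm$ depend on $P$ and $r$, but not on $k$. Choose $P$ so that the claim holds for $n+1$ consecutive values of $k$. Fix a block $\bpi$, and let $p_j=\pi_j^+\pi_j^-$. Evaluating $G_l$ at $(\bpi,\ldots,\bpi)$, we see that
$$k\mapsto F_l\Big(\frac{a_1}{a_3}\Big(\frac{p_1}{p_3}\Big)^k,\ \frac{a_2}{a_3}\Big(\frac{p_2}{p_3}\Big)^k\Big)$$
has $n+1$ zeros. It is a polynomial of degree $\leq n$, so it vanishes at $k=0$. This is (\ref{goal}). \qed

\subsection{Proof of theorem \ref{main}}
Let $\Or(Z_T)_{\leq n}$ be the finite-dimensional space of functions of weight $\leq n$. The restriction maps between these spaces are surjective. Set
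$$\mathcal D=\varinjlim_T\ \Or(Z_T)_{\leq n}^\vee\ .$$
Every rational cocycle $c$ defines an evaluation $\mathrm{ev}_c\in\mathcal D$. Let $\mathcal D_0$ be the span of the $\mathrm{ev}_{c^x}$ for $x\in X(K)$.

A linear form on $\mathcal D$ is a compatible family $F$ of functions of weight $\leq n$. By proposition \ref{sv}(i), it has a unique expression
$$F=\sum_lF_l(a,b)\,\Phi_l\ ,$$
where the $\Phi_l$ are the finitely many monomials of weight $\leq n$ in the $\LL_{\sigma,w}$. By uniqueness the coefficients are compatible as $T$ grows, so each $F_l$ is a polynomial of degree $\leq n$ on $(K^\times\otimes\Q)^2$.

Suppose that $F$ annihilates $\mathcal D_0$. By proposition \ref{sv}(ii) and theorem \ref{rigid}, every $F_l$ vanishes on the locus (\ref{cubic}). Hence $F(c)=0$ for all $c\in\Zmin_S(\Q)$. It follows that $\mathrm{ev}_c\in\mathcal D_0$ for all such $c$.

Let $W$ be the image of $\Or(Z_S)_{\leq n}$ in $\Or(\Zmin_S)$. The scheme $\Zmin_S$ is reduced with dense rational points, so there are $c_1,\ldots,c_N\in\Zmin_S(\Q)$ whose evaluations form a basis of $W^\vee$. Let $\ell_1,\ldots,\ell_N$ be the dual basis of $W$. We have shown that $\mathrm{ev}_{c_i}=\sum_{x\in D}n_{i,x}\,\mathrm{ev}_{c^x}$ for a finite set $D$ and some $n_{i,x}\in\Q$. Then (\ref{interp}) holds with $n_x=\sum_in_{i,x}\ell_i$. \qed

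\section{Application: virtual $S$-units}

\subsection{Proof of theorem \ref{Q1}}
Let $A$ be a $\Q$-algebra. An $A$-point of $V^1_D(X_S,M)$ is a divisor $\xi$ supported on $D$, with coefficients in $A$, together with a $\Pi'$-valued cocycle $c$ of $U_S$ such that $c(w)=\Li_w(\xi)$ for all $w\in M$. Since $U_S$ is free, every such cocycle lifts to $Z_S(A)$.

Consider case (2). A cocycle satisfying (\ref{cubic}) lies in the image by theorem \ref{main}. For the converse, let $\tau_v\in\uu_T$ be the element of weight one given by the valuation $v$. It acts trivially on $\Pi$, so any cocycle is a homomorphism on the subgroup which it generates. If $w$ has $i$ letters $e_0$ and $j$ letters $e_1$, it follows that $c(w)$ takes the value $v(a)^i(-v(b))^j/(i+j)!$ at $\exp\tau_v$. Thus
$$\big(c(e_1e_0e_0)+c(e_1e_1e_0)\big)(\exp\tau_v)=-\tfrac16\,v(a)\,v(b)\,\big(v(a)-v(b)\big)\ .$$
The left-hand side is linear in $c|_M$, and it vanishes for every $c^x$. So it vanishes for every cocycle which comes from a divisor.

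Now consider case (1), where $M$ is spanned by $e_0$ and the $e_1e_0^j$ with $j<n$. The group $U_S$ acts trivially on the depth one quotient \cite[\S9.4]{Brown}, so its cocycles are homomorphisms. The coefficients of $c(w)$, for $w\in M$, therefore have degree at most one in $b$. Let $W\subset\Or(Z_S)$ be their span.

An element of $W$ can be written $F=F_0+\sum_{v\in S}v(b)F_v$, where $F_0$ and the $F_v$ do not involve the valuations of $b$. Suppose that it vanishes on $\Zmin_S$. The component on which all $v(b)=0$ shows that $F_0=0$. The component on which $v(b)=v(a)$ for a single $v$, and the other valuations of $b$ vanish, shows that $F_v=0$. So $W$ injects into $\Or(\Zmin_S)$. Hence for any $c\in Z_S(A)$, the restriction $c|_M$ is an $A$-linear combination of restrictions of points of $\Zmin_S(\Q)$. Apply theorem \ref{main} to each of these. \qed

\subsection{Proof of theorem \ref{ideal}}
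Compare the vectors $(c(w))_{|w|\leq n}$, for $c\in\Zmin_S(\Q)$, with the vectors $(\Li_w(\xi))_{|w|\leq n}$, for $\xi$ unramified outside $S$. We claim that they have the same $\Q$-span. By theorem \ref{main}, every vector of the first kind is of the second kind.

Conversely, let $\xi=\sum n_x[x]$ be unramified outside $S$ and supported on $X_T$. Choose a retraction $\Or_T^\times\otimes\Q\to\Or_S^\times\otimes\Q$ which preserves the valuations in $S$. Its transpose, together with the generators $\tau_{m,i}$, defines a graded section $\iota$ of $U_T\to U_S$. The map $\iota^*:\Pe_T\to\Pe_S$ is the identity on $\Pe_S$, and $\iota^*c^x\in\Zmin_S(\Q)$. Therefore
$$\Li_w(\xi)=\iota^*\Li_w(\xi)=\sum_xn_x\,(\iota^*c^x)(w)\ .$$
This proves the claim, and with it the first assertion.

Choose $\xi_1,\ldots,\xi_N$ whose vectors form a basis for the span of all these vectors over the fraction field of $\Pe_S$. By Cramer's rule, the linear forms vanishing on that span are generated by the stated determinants. \qed

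\subsection{Remarks on Zagier's conjecture}\label{sectZagier}
Cocycles concentrated in a single weight give the following.

\begin{cor}
Let $m\geq2$. For each Lyndon word $w$ of length $m$, choose any $f_w\in K_{2m-1}(K)\otimes\Q$. There is a divisor $\xi=\sum n_x[x]$ on $X(K)$ such that $\Li_w(\xi)=f_w$ for all these words, and
$$\sum_xn_x\,Q(x,1-x)\,\Li_{w'}(x)=0$$
for every word $w'$ with $0<|w'|<m$ and every polynomial $Q:(K^\times\otimes\Q)^2\to\Q$ of degree $\leq m-|w'|$.
\end{cor}
\begin{proof}
Let $c\in\Zmin_\emptyset(\Q)$ have all coordinates of weight $<m$ equal to zero, and $\sum_it_{w,i}(c)f_{m,i}=f_w$. Comparing with the trivial cocycle in lemma \ref{coord} gives $c(w)=f_w$ and $c(w')=0$. Apply theorem \ref{main} with $n=m$.
\end{proof}

For $w=e_1e_0^{m-1}$, this says that classical polylogarithms with arguments in $K$ generate $K_{2m-1}(K)\otimes\Q$. That is the surjectivity statement in the formulation of Beilinson and Deligne \cite{BeDe}. The corollary shows that any other Lyndon word of length $m$ would serve equally well, and that different words can be assigned independent values.

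\subsection{Discussion}
\begin{enumerate}
\item The set $D$ cannot in general be taken inside $X_S$, which may be empty. Our proof gives no effective bound for $D$, since it uses (\ref{mitsui}) and a compactness argument.

\item Density among cocycles does not imply that the $\Li_w(x)$ generate all unipotent periods, which is Question 2 of \cite{Brown}. In fact they do not. For $K=\Q$, let $\tau=[[\tau_2,\tau_3],[\tau_2,\tau_5]]\neq0$. Every cocycle is a homomorphism on the subgroup generated in weight one, and $\mathrm{Lie}\,\Pi$ is one-dimensional in weight two. So every cocycle is trivial at $\exp\tau$, and no polynomial in the $\Li_w(x)$ separates $\exp\tau$ from the identity.

\item For a line with more punctures, the same argument would require proposition \ref{count} for several linear equations at once. We have not proved this.
\end{enumerate}

\end{document}
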